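\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,a4}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\sA}{{\mathcal A}}
\newcommand{\sF}{{\mathcal F}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sP}{{\mathcal P}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\G}{{\mathbb G}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Vect}{Vect}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}

\title[Riemann-Roch on K\"ahler manifolds]{Failure of Grothendieck's Riemann-Roch theorem on K\"ahler manifolds}
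\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Riemann-Roch theorem of SGA~6, which takes its values in the graded Grothendieck ring, is false for compact K\"ahler manifolds. It fails in every degree $\ge 2$ for the projection from the product of a very general two-dimensional torus with its dual, and the Adams-Riemann-Roch formula fails there as well. We also give a simply connected example, which is a product of two K3 surfaces.
\end{abstract}
\maketitle

\section{Introduction}\label{intro}

For a morphism $f:X\to Y$ of smooth projective varieties, Grothendieck's Riemann-Roch theorem \cite{BS58} can be stated without any auxiliary cohomology theory. Let $K^0(X)$ be the Grothendieck ring of vector bundles, $F^i(X)\subset K^0(X)_{\Q}$ the $\gamma$-filtration, and $\Gr^i(X)=F^i(X)/F^{i+1}(X)$. Set $d=\dim X-\dim Y$. The theorem has two parts. First, one has
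\begin{equation}\label{RR1}
f_*F^{i+d}(X)\subset F^i(Y),
\end{equation}
so that $f_*$ induces maps $f_!:\Gr^{i+d}(X)\to \Gr^i(Y)$. Second, for $x\in K^0(X)_\Q$,
\begin{equation}\label{RR2}
\ch(f_*x)=f_!\big(\ch(x)\td(T_f)\big).
\end{equation}
In this form it is proved in \cite[VIII, \S 3]{SGA6} for projective local complete intersection morphisms of schemes. To remove the projectivity hypothesis is one of the problems listed by Grothendieck in \cite[XIV, \S 2]{SGA6}.

\medskip

The same question arises for holomorphic maps of compact complex manifolds. It has a positive answer once $\Gr^\bullet$ is replaced by a suitable cohomology theory. This is due to O'Brian, Toledo and Tong \cite{OTT85} for Hodge cohomology, to Levy \cite{Lev87} for topological $K$-theory, and to Bismut, Shen and Wei \cite{BSW23} for Bott-Chern cohomology. Grivaux \cite{Gri10} treats rational Deligne cohomology when the map is projective. On a projective variety, $\Gr^\bullet$ is the rational Chow ring, which carries much more information than these theories. To our knowledge, the literature does not decide whether \eqref{RR1} and \eqref{RR2} themselves hold for compact K\"ahler manifolds.

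\medskip

In this article we show that they do not, even for the projection of a product of two surfaces onto one of its factors.

\medskip

We denote by $K(X)$ the Grothendieck group of coherent sheaves, and we set $f_*=\sum_j(-1)^jR^jf_*$. On a compact complex surface $Y$, every coherent sheaf has a finite resolution by vector bundles \cite{Sch82}. Thus $K^0(Y)=K(Y)$, and $f_*:K^0(X)\to K^0(Y)$ is defined. In higher dimension such resolutions need not exist \cite{Voi02}, and one may prefer to work with perfect complexes on $X$. The classes we construct on $X$ come from vector bundles, so they are counterexamples with either convention.

\medskip

Let $T$ be a complex torus of dimension $2$ with $\NS(T)=0$. A very general torus has this property. Let $\hat T$ be the dual torus, and let
$$p:X=\hat T\times T\to T$$
be the projection.

\begin{thm}\label{thm:main}
For all $i\ge 2$ and all $N\ge 1$, the image of $p_*F^N(X)\cap F^i(T)$ in $\Gr^i(T)$ has uncountable dimension over $\Q$. In particular \eqref{RR1} fails for $p$, and it still fails if $d$ is replaced by any larger integer. For $i\ge 2$, there is no linear map $p_!:\Gr^{i+2}(X)\to\Gr^i(T)$ for which \eqref{RR2} holds in degree $i$.
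\end{thm}

It follows that if one maps $\Gr^\bullet$ to a graded theory $A^\bullet$ in which the Riemann-Roch formula is true for $p$, then $\Gr^i(T)\to A^i(T)$ has a kernel of uncountable dimension for every $i\ge 2$.

\medskip

The Adams-Riemann-Roch formula expresses the theorem without using a Gysin map. As $T_p$ is trivial of rank $2$, for $p$ it reads $p_*(\psi^kx)=k^2\psi^k(p_*x)$.

\begin{thm}\label{thm:adams}
For every $k\ge 2$, there is a class $x\in K^0(X)$ such that
$$p_*(\psi^kx)-k^2\psi^k(p_*x)\notin F^3(T).$$
\end{thm}

These examples use line bundles in $\Pic^0$. However, the phenomenon persists on simply connected manifolds. Let $S$ and $\hat S$ be the Kummer K3 surfaces of $T$ and $\hat T$.

\begin{thm}\label{thm:K3}
Let $f:\hat S\times S\to S$ be the projection. Then $f_*F^N(\hat S\times S)\not\subset F^3(S)$ for all $N\ge 1$. There is no linear map $f_!$ of degree $-2$ for which \eqref{RR2} holds.
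\end{thm}

\begin{remark}
The classes which prove Theorem~\ref{thm:main} are multiples of differences of translates of one vector bundle. Translations act trivially on cohomology, which is why there is no conflict with \cite{OTT85}, \cite{Lev87} or \cite{BSW23}. Our method needs a non-algebraic target. We make no claim about maps from a K\"ahler manifold to a projective one.
\end{remark}

Let us describe the proofs. The difficulty is to show that a cohomologically trivial class does not lie in $F^3$.

\medskip

On an algebraic variety, a vector bundle is trivial at the generic point. On a surface without curves the opposite happens: a bundle is determined by its restriction to any non-empty Zariski open set. Vector bundles then form a Tannakian category, and each of them has a Galois group. A cocharacter of such a group defines a homomorphism of $\lambda$-rings to $\Z[t,t^{-1}]$, where the $\gamma$-filtration is given by the order of vanishing at $t=1$. This yields a lower bound for $\Gr^\bullet$. See Section~\ref{s:galois}. The Tannakian study of vector bundles goes back to Nori \cite{Nor76}, and the categories of sheaves on surfaces of this kind have been studied by Verbitsky \cite{Ver08}.

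\medskip

Elencwajg and Forster \cite{EF82} constructed a bundle $V$ of rank $2$ on $T$ which has no subsheaf of rank $1$. We show that its Galois group is $SL_2$ and that, up to a finite ambiguity, its translates give independent copies of $SL_2$. See Section~\ref{s:translates}.

\medskip

The Fourier transform turns multiplication by a line bundle in $\Pic^0(\hat T)$ into a translation of $T$. So \eqref{RR1} would force the class in $\Gr^2(T)$ of the translate of $V$ by $z$ to be a polynomial function of $z$. On abelian varieties, this is the mechanism by which Beauville \cite{Bea83} recovers Bloch's nilpotence theorem for zero-cycles. On $T$, it contradicts the independence of the translates. See Section~\ref{s:fourier}. In Section~\ref{s:kummer} we descend the construction to the Kummer surfaces.

\section{Galois groups of vector bundles on a surface without curves}\label{s:galois}

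This section provides the criterion by which we bound the $\gamma$-filtration, namely Proposition~\ref{prop:indep}.

\subsection{Reminders on the $\gamma$-filtration}\label{ss:gamma}
For a connected compact complex manifold $X$, exterior powers make $K^0(X)$ a $\lambda$-ring, augmented by the rank. For an augmented $\lambda$-ring $R$, the subspace $F^i\subset R_\Q$ is spanned by the products $\gamma^{i_1}(x_1)\cdots\gamma^{i_s}(x_s)$ with $\rk x_j=0$ and $\sum i_j\ge i$. We use the following standard facts (\cite[V, VI]{SGA6}, \cite[Ch.~III]{FL85}).
\begin{enumerate}
\item The $F^i$ are ideals, $F^iF^j\subset F^{i+j}$, and homomorphisms of augmented $\lambda$-rings respect the filtration.
\item If $x\in F^i$, then $\ch_j(x)=0$ for $j<i$, and $\ch_i(x)$ is the class of $x$ in $\Gr^i$.
\item The Adams operations are ring homomorphisms with $\psi^k\psi^l=\psi^{kl}$. They respect the filtration, and $\psi^k$ acts on $\Gr^i$ by $k^i$.
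\end{enumerate}
If $V$ is a bundle of rank $2$ with trivial determinant, then
\begin{equation}\label{F2}
[V]-2=-\gamma^2([V]-2)\in F^2.
\end{equation}
In the representation ring $R(\G_m)=\Z[t,t^{-1}]$, the elements of rank $0$ are the integral combinations of the $t^n-1$, and $\sum_k\gamma^k(t^n-1)s^k=1+(t^n-1)s$. Hence
\begin{equation}\label{Gm}
F^iR(\G_m)_\Q\subset (t-1)^i\,\Q[t,t^{-1}].
\end{equation}

\subsection{The Tannakian category}\label{ss:tannaka}
On a smooth surface, a reflexive sheaf is locally free. By Hartogs' theorem, a homomorphism of vector bundles defined outside a finite set extends uniquely, and an isomorphism extends to an isomorphism.

Let $Y$ be a connected compact complex surface which contains no curve. Then every proper analytic subset of $Y$ is finite. We denote by $\Vect(Y)$ the category of vector bundles on $Y$, the morphisms being all the $\sO_Y$-linear maps.

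\begin{lem}\label{lem:abelian}
The category $\Vect(Y)$ is Tannakian over $\C$. A complex in $\Vect(Y)$ is exact if and only if it is an exact complex of sheaves outside a finite set.
\end{lem}

\begin{proof}
Let $\varphi:E\to E'$ be a morphism. Its kernel as a map of sheaves is reflexive, so it is a kernel in $\Vect(Y)$. The double dual of its sheaf cokernel is a cokernel in $\Vect(Y)$. The rank of $\varphi$ is constant outside a finite set, and there both constructions agree with the usual ones. The map from the coimage to the image is therefore an isomorphism outside a finite set, hence everywhere. So $\Vect(Y)$ is abelian, with the stated exact complexes.

The usual tensor product makes $\Vect(Y)$ a rigid tensor category, and $\End(\sO_Y)=\C$. For $y\in Y$, the functor $E\mapsto E_y\otimes_{\sO_{Y,y}}{\rm Frac}(\sO_{Y,y})$ is an exact faithful tensor functor.
\end{proof}

For a bundle $W$, let $\langle W\rangle\subset\Vect(Y)$ be the full subcategory of subquotients of finite direct sums of the $W^{\otimes a}\otimes (W^\vee)^{\otimes b}$. A Tannakian category with a tensor generator over an algebraically closed field is neutral \cite[6.20]{Del90}. Thus $\langle W\rangle$ is equivalent to the category of representations of a complex algebraic group $G_W\subset GL_{\rk W}$, which we call the \emph{Galois group} of $W$. The equivalence preserves ranks and exterior powers. We use the same letter for an object of $\langle W\rangle$ and for the corresponding representation. If $E\in\langle W\rangle$, then $G_E$ is the image of $G_W$ in $GL(E)$.

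Let $R(Y)$ be the Grothendieck ring of the abelian category $\Vect(Y)$. All objects have finite length, so $R(Y)$ is free on the simple objects. It is thus the filtered union of the representation rings $R(G_W)$, and is an augmented $\lambda$-ring. By Lemma~\ref{lem:abelian}, the assignment $\sF\mapsto\sF^{\vee\vee}$ defines a map
\begin{equation}\label{generic}
K^0(Y)=K(Y)\to R(Y).
\end{equation}
It sends the class of a bundle to the class of the same bundle, so it is a homomorphism of augmented $\lambda$-rings.

\subsection{Independent copies of $SL_2$}
We say that a bundle $V$ is \emph{large} if it has rank $2$ and $G_V=SL_2$. Then $\det V$ is trivial, and the bundle $\ad V$ of trace free endomorphisms is a simple object of $\Vect(Y)$.

\begin{prop}\label{prop:indep}
Let $V_0,\ldots,V_m$ be large bundles on $Y$ such that $\ad V_j\not\cong\ad V_0$ for $j\ge 1$. Let $\xi=\sum_j a_j[V_j]\in R(Y)_\Q$ with $a_0\neq 0$.
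\begin{enumerate}
\item If $\ell$ is a linear combination of classes of line bundles, then $\xi+\ell\notin F^3R(Y)_\Q$.
\item If $L$ is a line bundle of infinite order and $i\ge 2$, then $\xi\cdot(1-[L])^{i-2}\notin F^{i+1}R(Y)_\Q$.
\end{enumerate}
\end{prop}

\begin{proof}
Assume that one of the two statements is false. Membership in a step of the $\gamma$-filtration is an identity involving finitely many bundles. So the statement is already false in $R(G)_\Q$, where $G=G_W$ and $W$ is the direct sum of all the bundles which occur.

Choose a Levi decomposition $G^0=U\rtimes H$ of the identity component, and let $Z$ be the connected centre of $H$. The map $G\to SL(V_j)$ is surjective, and so is its restriction to $G^0$. It kills $U$ and $Z$. Hence there is exactly one simple ideal $\mathfrak a_j$ of $\Lie H$ which acts non-trivially on $V_j$, and $\mathfrak a_j$ maps isomorphically to $\mathfrak{sl}(V_j)$. The kernel $\mathfrak k_j$ of $\Lie G\to\mathfrak{sl}(V_j)$ is the sum of $\Lie U$, of $\Lie Z$ and of the simple ideals different from $\mathfrak a_j$. This map is $G$-equivariant, so
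$$\ad V_j\cong \Lie G/\mathfrak k_j$$
as representations of $G$. If $\mathfrak a_j=\mathfrak a_0$, then $\mathfrak k_j=\mathfrak k_0$ and $\ad V_j\cong\ad V_0$. Therefore $\mathfrak a_j\neq\mathfrak a_0$ for $j\ge 1$.

We integrate $\mathfrak a_0$ to a homomorphism $SL_2\to H$, and denote by $\mu:\G_m\to G$ its restriction to the diagonal torus. Then $\mu$ has weights $\pm1$ on $V_0$. It acts trivially on $V_j$ for $j\ge 1$, and on every representation of rank $1$. Thus
$$\mu^*(\xi+\ell)=\rk(\xi+\ell)+a_0(t+t^{-1}-2).$$
This Laurent polynomial is not divisible by $(t-1)^3$. In view of \eqref{Gm}, this proves (1).

In case (2), $L$ is a character of $G$ of infinite order, so it is non-trivial on $G^0$. It is trivial on $U$ and on the derived group of $H$, so it is non-trivial on the torus $Z$. Choose a cocharacter $\nu$ of $Z$ whose weight $a$ on $L$ is not zero. It commutes with $\mu$ and acts trivially on all the $V_j$. Hence
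$$(\mu\nu)^*\big(\xi\cdot(1-[L])^{i-2}\big)=\big(\rk\xi+a_0(t+t^{-1}-2)\big)(1-t^a)^{i-2},$$
which is not divisible by $(t-1)^{i+1}$. This proves (2).
\end{proof}

\section{Translates of a bundle of rank two on a torus}\label{s:translates}

Here we produce bundles on $T$ to which Proposition~\ref{prop:indep} applies.

A curve on a compact K\"ahler surface has a non-zero class in the N\'eron-Severi group. So $T$ contains no curve, and Section~\ref{s:galois} applies to $Y=T$. We write $t_z$ for the translation by $z\in T$.

\subsection{The Galois group}
We use the following theorem of Elencwajg and Forster \cite{EF82}: \emph{on a complex torus of dimension $2$ with trivial N\'eron-Severi group, there is a vector bundle of rank $2$ which has no coherent subsheaf of rank $1$.} Let $V$ be such a bundle on $T$. It is a simple object of $\Vect(T)$. As $\Pic(T)=\Pic^0(T)$ is divisible, we may twist $V$ so that $\det V$ is trivial.

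\begin{prop}\label{prop:large}
The bundle $V$ is large.
\end{prop}

\begin{proof}
The group $G=G_V\subset SL_2$ acts irreducibly, so its unipotent radical is trivial. If $G\neq SL_2$, then $G^0$ is trivial or is a maximal torus.

Assume that $G$ is finite. The algebra of functions on $G$ corresponds to a bundle $\sA$ of commutative $\sO_T$-algebras. The trace form $\sA\to\sA^\vee$ is an isomorphism, since this is so for the algebra of functions on $G$. Thus $\sA$ is the algebra of a finite \'etale cover of $T$. As $\pi_1(T)$ is abelian, $\sA$ is a direct sum of line bundles. But $V$ is a direct summand of $\sA$, so it receives a non-zero map from a line bundle. This is a contradiction.

Assume that $G^0$ is a maximal torus. Then $G$ is its normalizer. The non-trivial character of $G/G^0$ corresponds to a line bundle $L$ of order $2$, and $V\otimes L\cong V$. As $\End(V)=\C$, we can scale this isomorphism so that it makes $V$ a module over $\sO_T\oplus L=h_*\sO_{T'}$, where $h:T'\to T$ is the connected \'etale double cover defined by $L$. Hence $V=h_*M$ for a line bundle $M$ on $T'$. The torus $T'$ is isogenous to $T$, so $\NS(T')=0$ and $\Pic(T')=h^*\Pic^0(T)$. Writing $M=h^*M_0$, we find $V\cong M_0\oplus (M_0\otimes L)$, which is again a contradiction.
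\end{proof}

Since $t_z^*$ is a tensor autoequivalence of $\Vect(T)$, all the translates $V_z=t_z^*V$ are large.

\subsection{The stabilizer}
Set $A=\ad V$ and $\Sigma=\{z\in T\ ;\ t_z^*A\cong A\}$. This is a subgroup of $T$, and
\begin{equation}\label{stab}
\ad V_z\cong\ad V_{z'}\iff z-z'\in\Sigma.
\end{equation}
The next statement also follows from Matsushima's description of homogeneous bundles \cite{Mat59}. We give a direct argument.

\begin{prop}\label{prop:finite}
The group $\Sigma$ is finite.
\end{prop}

\begin{proof}
Both $A$ and $t_z^*A$ are simple objects. So $\Hom(A,t_z^*A)$ has dimension $1$ for $z\in\Sigma$, and is zero otherwise. By semicontinuity, $\Sigma$ is an analytic subset of $T$. It is therefore finite or equal to $T$.

Assume that $\Sigma=T$. By Grauert's base change theorem, the spaces $\Hom(A,t_z^*A)$ form a line bundle on $T$. Thus for $z$ near $0$ there is a holomorphic family of isomorphisms $\varphi_z:A\to t_z^*A$ with $\varphi_0={\rm id}$. The formula
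$$\nabla_v(s)=\frac{d}{d\epsilon}\Big|_{\epsilon=0}\varphi_{\epsilon v}^{-1}(t_{\epsilon v}^*s),\qquad v\in\Lie T,$$
defines a holomorphic connection on $A$. As $\Omega^2_T$ is trivial and $\End(A)=\C$, its curvature is $\omega\cdot{\rm id}_A$ for a $2$-form $\omega$. The trace $3\omega$ is the curvature of a holomorphic connection on $\det A\cong\sO_T$. It vanishes because the holomorphic $1$-forms on $T$ are closed. So $\nabla$ is flat. Its monodromy is abelian, hence has a common eigenvector, and $A$ has a subbundle of rank $1$. This contradicts the simplicity of $A$.
\end{proof}

\section{The Fourier transform and the $\gamma$-filtration}\label{s:fourier}

We now prove Theorems~\ref{thm:main} and~\ref{thm:adams}.

\subsection{The Fourier transform}
Let $q:X\to\hat T$ be the other projection, and let $\sP$ be the normalized Poincar\'e bundle on $X$. For $y\in T$, set $P_y=\sP|_{\hat T\times\{y\}}$. From now on we omit the brackets around classes of line bundles. One has
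$$P_yP_{y'}=P_{y+y'},\qquad (1\times t_y)^*\sP=\sP\cdot q^*P_y,\qquad (1\times n_T)^*\sP=\sP^n,$$
where $n_T$ is the multiplication by $n$ on $T$. Define
$$\Phi:K(\hat T)\to K(T),\qquad \Phi(w)=p_*(\sP\cdot q^*w).$$
The second of these identities gives
\begin{equation}\label{exchange}
\Phi(w\cdot P_y)=t_y^*\Phi(w).
\end{equation}
The functor $Rp_*(\sP\otimes q^*(-))$ is an equivalence between the bounded derived categories of complexes with coherent cohomology on $\hat T$ and on $T$ (\cite[Thm.~2.2]{Muk81}; see \cite{BBP07} for complex tori). So $\Phi$ is bijective. As $\hat T$ is a surface, $K(\hat T)=K^0(\hat T)$. We fix the class
$$w\in K^0(\hat T)\quad\text{with}\quad\Phi(w)=[V].$$

\subsection{Proof of Theorem~\ref{thm:main}}
Fix a point $y\in T$ of infinite order and a line bundle $L$ on $T$ of infinite order. For $z\in T$, set
$$x_z=\sP\cdot q^*\big(w\cdot P_z\cdot(1-P_y)^N\big)\cdot p^*(1-L)^{i-2}.$$
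This class is a multiple of the $N$-th power of an element of rank $0$, so $x_z\in F^N(X)$. By \eqref{exchange} and the projection formula,
$$p_*x_z=\xi_z\cdot(1-L)^{i-2},\qquad \xi_z=\sum_{j=0}^N(-1)^j\binom Nj[V_{z+jy}].$$
The coefficients of $\xi_z$ add up to $0$. So $\xi_z\in F^2(T)$ by \eqref{F2}, and $p_*x_z\in F^i(T)$.

Let $z_1,\ldots,z_m$ be pairwise distinct modulo $\Z y+\Sigma$. Since $\Sigma$ is finite and $y$ has infinite order, the points $z_k+jy$ are pairwise distinct modulo $\Sigma$. By \eqref{stab}, the bundles $\ad V_{z_k+jy}$ are pairwise non-isomorphic. Consider a combination $\xi=\sum_k b_k\xi_{z_k}$ with $b_1\neq0$. The coefficient of $[V_{z_1}]$ in $\xi$ is $b_1$. By Proposition~\ref{prop:indep}(2), the image of $\sum_k b_k\,p_*x_{z_k}$ under \eqref{generic} is not in $F^{i+1}R(T)_\Q$. Hence the classes $p_*x_{z_k}$ are linearly independent in $\Gr^i(T)$. As $T/(\Z y+\Sigma)$ is uncountable, this proves the first assertion, and with it the failure of \eqref{RR1}.

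Finally take $N\ge i+3$. Then $\ch_{i+2}(x_z)=0$, whereas $\ch_i(p_*x_z)\neq0$. Since $\td(T_p)=1$, no linear map $p_!$ satisfies \eqref{RR2} in degree $i$. \qed

\subsection{Proof of Theorem~\ref{thm:adams}}
Assume that $p_*(\psi^kx)\equiv k^2\psi^k(p_*x)$ modulo $F^3(T)$ for all $x\in K^0(X)$. As $\psi^k$ respects $F^3(T)$, the same congruence holds with $k$ replaced by any power $n$ of $k$. We apply it to $x=\sP\cdot q^*w$. By flat base change,
$$p_*(\psi^nx)=p_*(\sP^n\cdot q^*\psi^nw)=n_T^*\Phi(\psi^nw).$$
This class is fixed by $t_z^*$ whenever $nz=0$. Since $p_*x=[V]$ and $t_z^*$ respects $F^3(T)$, we obtain $\psi^n([V]-[V_z])\in F^3(T)$ for all such $z$. The class $[V]-[V_z]$ lies in $F^2(T)$, and $\psi^n$ acts on $\Gr^2(T)$ by $n^2$. Hence
$$[V]-[V_z]\in F^3(T)\qquad\text{if } nz=0.$$
For $n$ large, there is a point $z\notin\Sigma$ with $nz=0$. This contradicts Proposition~\ref{prop:indep}(1). \qed

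\section{Kummer surfaces}\label{s:kummer}

It remains to prove Theorem~\ref{thm:K3}. The line bundle $P_y$ does not descend to $\hat S$, and we replace it by a bundle of rank $2$.

\subsection{Comparison with the torus}
Let $\iota=-1$ on $T$. Let $\sigma:\tilde T\to T$ be the blow up of the set $T[2]$ of its fixed points, and let $\pi:\tilde T\to S$ be the quotient map, which is finite and flat of degree $2$. For a coherent sheaf $\sF$ on $S$, set
$$r(\sF)=(\sigma_*\pi^*\sF)^{\vee\vee}.$$
Outside a finite subset of $T$, this is the pull-back of $\sF$ by the \'etale map $T\setminus T[2]\to S$. By Lemma~\ref{lem:abelian} and Hartogs' theorem, $r$ is exact, and on vector bundles it commutes with tensor products and exterior powers. So it induces a homomorphism of augmented $\lambda$-rings
$$r:K^0(S)=K(S)\to R(T).$$
The higher direct images under $\sigma$ are supported on $T[2]$, and over $T\setminus T[2]$ the map $\pi$ is a Galois cover with group $\{1,\iota\}$. Hence for $a\in K(\tilde T)$ one has
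\begin{equation}\label{trace}
r(\pi_*a)=\sigma_*a+\iota^*\sigma_*a\qquad\text{in } R(T).
\end{equation}

\subsection{Choice of the bundle and of the point}
The set $\Sigma'=\{z\in T\ ;\ t_z^*A\cong\iota^*A\}$ is empty or is a coset of $\Sigma$, so it is finite. Since $\iota^*t_c^*=t_{-c}^*\iota^*$, replacing $V$ by $V_c$ replaces $\Sigma'$ by $\Sigma'-2c$. We may thus assume that $0\notin\Sigma'$, and we choose $w$ accordingly. Avoiding a countable set, we then choose a point $y\in T$ of infinite order with $\Z y\cap\Sigma'=\emptyset$. With these choices,
\begin{equation}\label{choice}
\ad V_{jy}\not\cong\ad V\quad(j\neq0),\qquad \ad(\iota^*V_{jy})\not\cong\ad V\quad(j\in\Z).
\end{equation}

\subsection{Proof of Theorem~\ref{thm:K3}}
Let $\hat\sigma:T_1\to\hat T$ and $\hat\pi:T_1\to\hat S$ be the analogues of $\sigma$ and $\pi$ for $\hat T$. Set
$$\beta=\hat\sigma\times\sigma:T_1\times\tilde T\to X,\qquad \Pi=\hat\pi\times\pi:T_1\times\tilde T\to\hat S\times S.$$
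We denote by $\tilde q$ and $\tilde p$ the projections of $T_1\times\tilde T$ to $T_1$ and $\tilde T$, and by $g$ the projection of $\hat S\times S$ to $\hat S$.

The sheaf $B=\hat\pi_*\hat\sigma^*P_y$ is a vector bundle of rank $2$ on $\hat S$. As $\Pi$ is finite and flat, $\Pi_*$ preserves vector bundles. So we can define
$$x=\Pi_*\beta^*(\sP\cdot q^*w)\cdot g^*([B]-2)^N\in F^N(\hat S\times S).$$
Set $b=\hat\pi^*([B]-2)^N\in K^0(T_1)$. By the projection formula for $\Pi$,
$$f_*x=\pi_*a,\qquad a=\tilde p_*\big(\beta^*(\sP\cdot q^*w)\cdot\tilde q^*b\big).$$
The map $1\times\sigma$ is the blow up of a smooth centre, so $(1\times\sigma)_*(1\times\sigma)^*={\rm id}$. Together with flat base change for $q$, this gives $\beta_*\tilde q^*b=q^*\hat\sigma_*b$. The projection formula for $\beta$ now yields
\begin{equation}\label{push}
\sigma_*a=\Phi(w\cdot\hat\sigma_*b).
\end{equation}

We compute the right hand side. Outside $\hat T[2]$, the sheaf $\hat\sigma_*\hat\pi^*B^{\otimes k}$ is isomorphic to $(P_y\oplus P_{-y})^{\otimes k}$. It therefore maps to this bundle, which is its double dual, with kernel and cokernel of finite length. The higher direct images have finite length as well. Hence
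$$\hat\sigma_*b=(P_y+P_{-y}-2)^N+e,$$
where $e$ is a combination of classes $[\sO_u]$ of points $u\in\hat T$. One has $w\cdot[\sO_u]=\rk(w)[\sO_u]$, and $\Phi([\sO_u])$ is the class of the line bundle $\sP|_{\{u\}\times T}$. Combining \eqref{exchange}, \eqref{trace} and \eqref{push}, we obtain
$$r(f_*x)=\sum_{j=-N}^N(-1)^{N+j}\binom{2N}{N+j}\big([V_{jy}]+[\iota^*V_{jy}]\big)+\ell,$$
where $\ell$ is a combination of classes of line bundles.

All the bundles of rank $2$ in this sum are large. By \eqref{choice}, Proposition~\ref{prop:indep}(1) applies with $V_0=V$ and $a_0=(-1)^N\binom{2N}{N}$. Thus $r(f_*x)\notin F^3R(T)_\Q$, and so $f_*x\notin F^3(S)$.

It follows that $\ch_i(f_*x)\neq0$ for some $i\le2$. If $N\ge5$, then $\ch(x)\td(T_f)$ has no component of degree $\le4$. So \eqref{RR2} fails for every linear map $f_!$ of degree $-2$. \qed

\end{document}
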